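\documentclass[10pt,DIV=11,a4paper]{scrartcl}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\hyp}[1]{\textbf{(H\ref{#1})}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{The Kato square root problem for rough hypoelliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
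  We solve the Kato square root problem for hypoelliptic operators with a
  drift and bounded measurable complex coefficients. The result covers the
  kinetic Fokker--Planck operator, homogeneous groups, and all H\"ormander
  vector fields on a compact manifold. Following an idea of Dietert and
  Hirsch, we compare the rough operator with a smooth one, for which a local
  estimate is enough.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A density that is transported in the position $x\in\R^n$ and diffuses in the
velocity $v\in\R^n$ is governed by the kinetic Fokker--Planck operator
\begin{equation}\label{eq:kinetic}
  L=\partial_t+v\cdot\nabla_x-\nabla_v\cdot(a\nabla_v).
\end{equation}
In nonlinear models the matrix $a=a(t,x,v)$ is built from the unknown, so one
wants to use only that it is bounded and elliptic. For such rough coefficients
there is now a De Giorgi--Nash--Moser theory \cite{GIMV,DH} and a theory of
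weak solutions \cite{AAMN,AIN}.

Another classical question about rough coefficients goes back to Kato
\cite{Kato}. The domain of $L$ depends on $a$ in an uncontrolled way. Is the
domain of $\sqrt L$ nevertheless an explicit space, independent of $a$? By the
counterexamples of Lions \cite{Lions} and McIntosh \cite{McI72}, abstract
operator theory cannot decide this. For elliptic operators on $\R^n$ the
answer is the theorem of Auscher, Hofmann, Lacey, McIntosh and Tchamitchian
\cite{AHLMT}. For parabolic operators with coefficients measurable in all
variables, Auscher, Egert and Nystr\"om \cite{AEN} proved that the domain
consists of the functions with one derivative in space and half a derivative
in time.

For \eqref{eq:kinetic} one therefore expects
\begin{equation}\label{eq:expected}
  \|\sqrt L\,u\|_{L^2}\approx\|\nabla_vu\|_{L^2}
  +\big\||\partial_t+v\cdot\nabla_x|^{1/2}u\big\|_{L^2}.
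\end{equation}
The parabolic theory starts from the hidden coercivity of Kaplan
\cite{Kaplan}: one tests the equation with the Hilbert transform in time of
the solution, which is allowed because this transform commutes with the
gradient. Here this step fails. If $(\tau,k)$ is the Fourier variable of
$(t,x)$, the Hilbert transform along the drift has the symbol
$\mathrm{i}\operatorname{sgn}(\tau+k\cdot v)$. It jumps in $v$, so even a
Schwartz function is in general mapped to a function whose velocity gradient
is not in $L^2$.

\subsection{General setting and main results}

We prove \eqref{eq:expected} and its analogue for general hypoelliptic
operators. The starting point is the observation of Dietert and Hirsch
\cite{DH} that a rough equation can be read as the smooth equation with a
source in divergence form, and that the energy estimate controls this source.
We show that this comparison can replace both the hidden coercivity and the
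Fourier analysis.

Let $M$ be a connected smooth manifold without boundary, with a smooth
positive density $\mathrm{d}z$. Let $X_0,X_1,\dots,X_m$ be smooth real vector
fields with bounded divergence whose iterated brackets span every tangent
space. Functions are complex valued, $\|\cdot\|$ is the norm of $L^2(M)$, and
a star denotes the adjoint. Put
\[
  Y=X_0+\tfrac12\dv X_0,\qquad Du=(u,X_1u,\dots,X_mu),
\]
so that $Y^*=-Y$. The \emph{rough} and the \emph{smooth} operator are
\begin{equation}\label{eq:T}
  T=Y+D^*AD\qquad\text{and}\qquad T_0=Y+D^*D.
\end{equation}
Here $A:M\to\C^{(m+1)\times(m+1)}$ is measurable and, for constants
$0<\alpha\le1\le\Lambda$,
\begin{equation}\label{eq:elliptic}
  \re(A\xi\cdot\bar\xi)\ge\alpha|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|
  \qquad\text{for all }\xi\in\C^{m+1}.
\end{equation}

\begin{remark}
  Any operator
  $X_0u+\sum_{i,j}X_i^*(a^{ij}X_ju)+\sum_i\big(X_i^*(b^iu)+c^iX_iu\big)+eu$
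  with bounded measurable coefficients and elliptic $(a^{ij})$ has the form
  \eqref{eq:T} after adding a large constant.
\end{remark}

The drift counts as two derivatives. Thus a product
$X_I=X_{i_1}\cdots X_{i_k}$ has a weight $|I|$, to which each factor $X_0$
contributes $2$ and every other factor contributes $1$. The distance is chosen
accordingly.

\begin{definition}[Control distance]\label{def:d}
  The distance $d(z,z')$ is the infimum of all $r>0$ for which $z$ and $z'$
  are joined by an absolutely continuous curve $\gamma:[0,1]\to M$ with
  \[
    \dot\gamma=r^2c_0(s)X_0(\gamma)+r\sum_{i=1}^mc_i(s)X_i(\gamma),
    \qquad\sum_{i=0}^m|c_i(s)|^2\le1 .
  \]
  We write $B(z,r)$ for its open balls.
\end{definition}

By Chow's theorem, $d$ is a metric that induces the topology of $M$. We make
three assumptions, none of which involves $A$. The first two concern the
geometry.

\begin{hypothesis}\label{h:doubling}
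  Closed balls are compact, and $|B(z,2r)|\le C|B(z,r)|$ for all $z\in M$ and
  $r>0$.
\end{hypothesis}

\begin{hypothesis}\label{h:cutoff}
  There is $c\in(0,1)$ such that for all $z\in M$ and $r\in(0,1]$ some
  $\chi\in C_c^\infty(B(z,r);[0,1])$ satisfies $\chi=1$ on $B(z,cr)$ and
  $r^2|X_0\chi|+r\sum_{i\ge1}|X_i\chi|\le C$.
\end{hypothesis}

The third is a scale-invariant form of the hypoellipticity of the smooth
operator.

\begin{hypothesis}\label{h:smooth}
  There is $N\ge1$ such that, for all $z\in M$, $r\in(0,1]$, smooth $w$ and
  $0\le|I|\le3$,
  \[
    r^{|I|}|X_Iw(z)|\le C\sum_{j=0}^N
    \Big(\fint_{B(z,r)}|(r^2T_0)^jw|^2\Big)^{1/2},
  \]
  and the same holds with $T_0^*$ in place of $T_0$.
\end{hypothesis}

Let $H^1=\{u\in L^2:Du\in L^2\}$ with the norm $\|Du\|$, and let $H^{-1}$ be
its antidual. Weak solutions belong to
\[
  W=\{u\in H^1:Yu\in H^{-1}\}.
\]
On the domain $\dom T=\{u\in H^1:Tu\in L^2\}\subset W$, the operator $T$ is
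maximal accretive, and $Y$ is skew-adjoint on its maximal domain
(Lemma~\ref{lem:spaces}). Hence $\sqrt T$ and the polar decomposition
$Y=J|Y|$ are defined. The \emph{energy space} is the Hilbert space
\[
  V=H^1\cap\dom|Y|^{1/2},\qquad\|u\|_V^2=\|Du\|^2+\||Y|^{1/2}u\|^2,
\]
and it carries the bounded form
\[
  \ft(u,\varphi)=\la ADu,D\varphi\ra+\la J|Y|^{1/2}u,|Y|^{1/2}\varphi\ra .
\]
Constants in $\lesssim$ and $\approx$ depend only on $m$, $\alpha$, $\Lambda$,
the bound on the divergences and the constants in the hypotheses.

Our first theorem is the substitute for hidden coercivity.

\begin{thm}[Energy space]\label{thm:energy}
  Assume \hyp{h:doubling}--\hyp{h:smooth}. Then $W\subset V=\dom\sqrt{T_0}$
  and $\|\sqrt{T_0}\,u\|\approx\|u\|_V$. For every $A$ satisfying
  \eqref{eq:elliptic}, the map $u\mapsto\ft(u,\cdot)$ agrees with $T$ on $W$
  and is an isomorphism from $V$ onto its antidual $V^*$, with
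  $\|\ft(u,\cdot)\|_{V^*}\approx\|u\|_V$.
\end{thm}

The second theorem solves the square root problem.

\begin{thm}[Square root estimate]\label{thm:kato}
  Assume \hyp{h:doubling}--\hyp{h:smooth}. For every $A$ satisfying
  \eqref{eq:elliptic} we have $\dom\sqrt T=\dom\sqrt{T^*}=V$ and
  \[
    \|\sqrt T\,u\|\approx\|u\|+\sum_{i=1}^m\|X_iu\|+\||Y|^{1/2}u\|
    \qquad\text{for all }u\in V.
  \]
\end{thm}

As in the elliptic case, this gives a perturbation result.

\begin{cor}\label{cor:lipschitz}
  Assume \hyp{h:doubling}--\hyp{h:smooth}, and let $T,T'$ belong to
  coefficients $A,A'$ satisfying \eqref{eq:elliptic}. Then
  $\|(\sqrt T-\sqrt{T'})u\|\lesssim\|A-A'\|_{L^\infty}\|u\|_V$ for all
  $u\in V$.
\end{cor}

Section~\ref{sec:prelim} collects the tools. Theorem~\ref{thm:energy} is
proved in Section~\ref{sec:energy}, and Theorem~\ref{thm:kato} and its
corollaries in Section~\ref{sec:kato}. The appendices treat the function
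spaces and verify the hypotheses.

\subsection{Application to hypoelliptic operators}

The hypotheses follow from classical results about smooth vector fields.

\begin{prop}\label{prop:examples}
  The hypotheses \hyp{h:doubling}--\hyp{h:smooth} hold in each of the
  following cases.
  \begin{enumerate}
  \item[(a)] $M$ is a homogeneous Lie group with its Haar measure, and the
    fields are left invariant and generate the Lie algebra, with $X_0$
    homogeneous of degree $2$ and $X_1,\dots,X_m$ of degree $1$.
  \item[(b)] $M=\R^{2n}$ with $X_0=v\cdot\nabla_x$ and $X_i=\partial_{v_i}$.
  \item[(c)] $M$ is compact, and $X_0,\dots,X_m$ are arbitrary smooth vector
    fields satisfying the bracket condition.
  \end{enumerate}
\end{prop}

Case (a) contains \eqref{eq:kinetic}, for the group law and dilations
\[
  (t,x,v)\circ(t',x',v')=(t+t',x+x'+t'v,v+v'),\qquad
  \delta_r(t,x,v)=(r^2t,r^3x,rv).
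\]
It also contains homogeneous Kolmogorov operators of any step and parabolic
operators on Carnot groups. In cases (a) and (b), scaling removes the term
$\|u\|$.

\begin{cor}\label{cor:kinetic}
  In case (a) or (b), let $L=X_0+\sum_{i,j=1}^mX_i^*a^{ij}X_j$, where the
  complex measurable matrix $a$ satisfies \eqref{eq:elliptic} on $\C^m$. Then
  $\dom\sqrt L=V$ and
  \[
    \|\sqrt L\,u\|\approx\sum_{i=1}^m\|X_iu\|+\||X_0|^{1/2}u\|.
  \]
  In particular \eqref{eq:expected} holds. For \eqref{eq:kinetic} and in case
  (b), moreover, $\||\nabla_x|^{1/3}u\|\lesssim\|\sqrt L\,u\|$. In case (b)
  the solution $f(t)=\ee^{-tL}f_0$ of
  $\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot(a(x,v)\nabla_vf)$ with
  $f_0\in V$ satisfies
  \begin{equation}\label{eq:propagation}
    \sup_{t\ge0}\Big(\|\nabla_vf(t)\|+\||v\cdot\nabla_x|^{1/2}f(t)\|
    +\||\nabla_x|^{1/3}f(t)\|\Big)
    \lesssim\|\nabla_vf_0\|+\||v\cdot\nabla_x|^{1/2}f_0\|.
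  \end{equation}
\end{cor}

The energy estimate controls $\nabla_vf$ only in $L^2$ in time. By
\eqref{eq:propagation} it is controlled at every time, although $a$ is merely
measurable.

\subsection{Comparison with the literature}

Without a drift, the square root problem was solved on $\R^n$ in \cite{AHLMT},
on compact Riemannian manifolds by Axelsson, Keith and McIntosh \cite{AKM},
and for subelliptic operators on Lie groups by Bandara, ter Elst and McIntosh
\cite{BEM}. For the drift $\partial_t$ it was solved by Nystr\"om \cite{Nys}
for time-independent coefficients and in \cite{AEN} in general. Ataei, Egert
and Nystr\"om \cite{AtEN} gave a proof at the level of second order operators,
which also allows Muckenhoupt weights. We know of no earlier solution with
rough coefficients in which the drift does not commute with the diffusion, and
of none for general H\"ormander vector fields. We do not treat weights,
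boundary conditions or $L^p$ estimates.

Section~\ref{sec:kato} follows the scheme of \cite{AHLMT}: off-diagonal
bounds, reduction to a Carleson measure, and a local $T(b)$ argument with a
stopping time. Test functions that need no linear coordinates are taken from
\cite{AKM}, and working directly with the second order operator in the
presence of a drift is as in \cite{AtEN}. The new part is the way the drift is
handled. Functions are decomposed with the resolvent of $T_0$, and the test
functions are estimated in $V$ by comparison with $T_0$.

This comparison, and the format of assuming estimates only for the smooth
problem, come from \cite{DH}. There it is combined with a maximum principle to
prove a supremum bound and a weak Harnack inequality. We combine it with
duality, which allows complex coefficients. In the kinetic case, Auscher,
Imbert and Niebel \cite{AIN} used the constant coefficient operator to obtain
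embeddings and the energy identity, and Lemma~\ref{lem:spaces} is a version of
that argument. The gain of one third of a derivative in $x$ for weak solutions
is due to Bouchut \cite{Bouchut}; see \cite{AN} for a recent study of kinetic
Sobolev spaces.

\section{Preliminaries}\label{sec:prelim}

From now on we assume \hyp{h:doubling}--\hyp{h:smooth}. Replacing $X_0$ by
$-X_0$ and $A$ by $A^*$ preserves all assumptions and the space $V$. Hence
every statement below also holds for the adjoint operators.

We first construct cutoffs from the distance.

\begin{lemma}\label{lem:smoothing}
  Let $f:M\to\R$ be $1$-Lipschitz and $r\in(0,1]$. There is a smooth $f_r$
  with $|f_r-f|\le r$, $|X_0f_r|\lesssim r^{-1}$ and $|X_if_r|\lesssim1$ for
  $i\ge1$.
\end{lemma}

\begin{proof}
  Take a maximal $cr$-separated set $(z_j)$ and the cutoffs $\chi_j$ of
  \hyp{h:cutoff} for $B(z_j,r)$. These balls have bounded overlap and
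  $\sum_k\chi_k\ge1$. Hence $\phi_j=\chi_j/\sum_k\chi_k$ is a partition of
  unity with the same derivative bounds, up to a constant. Put
  $f_r=\sum_jf(z_j)\phi_j$ and use
  $X_if_r(z)=\sum_j(f(z_j)-f(z))X_i\phi_j(z)$ for $0\le i\le m$.
\end{proof}

The next lemma is proved in Appendix~\ref{sec:spaces}.

\begin{lemma}\label{lem:spaces}
  The operator $Y$ with its maximal domain is skew-adjoint. The space
  $C_c^\infty$ is dense in $H^1$ and in $W$, and
  $\la Yu,\varphi\ra=-\la u,Y\varphi\ra$ for $u,\varphi\in W$. For $s\ge0$ the
  map $s+T:W\to H^{-1}$ is an isomorphism. In $L^2$ the operator $T-\alpha$ is
  maximal accretive, and the adjoint of $T$ is $-Y+D^*A^*D$.
\end{lemma}

\minisec{Square roots}

We use the following standard facts; see \cite{McI86} and \cite[Chapters~3
and~7]{Haase}. Let $S-\alpha$ be maximal accretive on a Hilbert space. Then
$\sqrt S$ is boundedly invertible, $(\sqrt S)^*=\sqrt{S^*}$, and $\dom S$ is a
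core for $\sqrt S$. Moreover, with constants depending only on $\alpha$,
\begin{equation}\label{eq:quadratic}
  \|\sqrt S\,u\|^2\approx\|u\|^2+\int_0^1
  \big\|\lambda^{-1}\big(u-(1+\lambda^2S)^{-1}u\big)\big\|^2
  \frac{\mathrm{d}\lambda}{\lambda},
\end{equation}
and $u\in\dom\sqrt S$ if and only if the right-hand side is finite. Since
$\sqrt{S^*}$ maps $\dom S^*$ onto $\dom\sqrt{S^*}$, the definition of the
adjoint gives
\begin{equation}\label{eq:duality}
  |\la u,S^*\varphi\ra|\le K\|\sqrt{S^*}\varphi\|\ \text{ for all }
  \varphi\in\dom S^*
  \quad\Longrightarrow\quad u\in\dom\sqrt S,\ \ \|\sqrt S\,u\|\le K.
\end{equation}

\minisec{Dyadic cubes}

By \hyp{h:doubling} and Christ's theorem \cite[Theorem~11]{Christ}, there are
$\delta,\vartheta\in(0,1)$ and nested partitions $\mathcal Q_k$, $k\ge0$, of
$M$ up to null sets into open \emph{cubes} with the following properties. A
cube $Q\in\mathcal Q_k$, whose size we denote by $\ell(Q)=\delta^k$, has
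diameter $\lesssim\ell(Q)$ and contains a ball of radius $\gtrsim\ell(Q)$. Its
boundary is thin:
\begin{equation}\label{eq:thin}
  |\{z\in Q:d(z,M\setminus Q)\le\tau\ell(Q)\}|\lesssim\tau^\vartheta|Q|
  \qquad\text{for }\tau>0.
\end{equation}
Cubes of different generations are regarded as different. For
$\delta^{k+1}<\lambda\le\delta^k$ we call $\mathcal Q_k$ the cubes \emph{of
scale $\lambda$}. We write $\Pi_\lambda F$ for the function that equals the
average $F_Q=\fint_QF$ on each such cube $Q$. For fixed $\kappa>0$, doubling
gives
\begin{equation}\label{eq:sums}
  \int_M\ee^{-\kappa d(z,Q)/\lambda}\dd z\lesssim|Q|
  \quad\text{for $Q$ of scale $\lambda$},\qquad
  \sup_z\sum_{Q\text{ of scale }\lambda}\ee^{-\kappa d(z,Q)/\lambda}\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:average}
  For $w\in H^1$, a cube $Q$ and $\tau\in(0,1]$,
  \[
    |(Dw)_Q|\lesssim\frac1{\tau\ell(Q)}\Big(\fint_Q|w|^2\Big)^{1/2}
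    +\tau^{\vartheta/2}\Big(\fint_Q|Dw|^2\Big)^{1/2}.
  \]
\end{lemma}

\begin{proof}
  Let $r=\tau\ell(Q)\le1$. The component $w$ of $Dw$ is bounded by the first
  term. For the others let $f=d(\cdot,M\setminus Q)$ and $\chi=\psi(f_r/r)$,
  where $\psi:\R\to[0,1]$ is smooth, vanishes on $(-\infty,2]$ and equals $1$
  on $[3,\infty)$. (If $Q=M$, take $\chi=1$.) Then $\chi\in C_c^\infty(Q)$,
  $\chi=1$ on $\{f\ge4r\}$, and $|X_i^*\chi|\lesssim r^{-1}$ for $i\ge1$. Now
  apply the Cauchy--Schwarz inequality and \eqref{eq:thin} to
  \[
    \int_QX_iw=\int_Qw\,X_i^*\chi+\int_Q(1-\chi)X_iw.\qedhere
  \]
\end{proof}

\section{The energy space}\label{sec:energy}

This section contains all the information that we extract from the smooth
problem. For $\mu\in(0,1]$ let
\[
  R_\mu=(1+\mu^2T_0)^{-1}.
\]
This is a contraction on $L^2$, and its $N$-th power serves as a mollifier at
the scale $\mu$.

\begin{lemma}\label{lem:mollifier}
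  Let $g\in L^2$ and $w=R_\mu^Ng$. Then $\|X_Iw\|\lesssim\mu^{-|I|}\|g\|$ for
  $|I|\le3$, and
  \begin{equation}\label{eq:bernstein}
    \|w\|+\mu\|Dw\|+\mu^2\|Yw\|+\mu^2\|D^*Dw\|\lesssim\|g\|.
  \end{equation}
  If $g\in C_c^\infty$, there is $G\ge0$ with $\|G\|\lesssim\mu^{-2}\|g\|$ and
  \begin{equation}\label{eq:hajlasz}
    |Dw(z)-Dw(z')|\le d(z,z')\big(G(z)+G(z')\big)\qquad\text{for all }z,z'\in M.
  \end{equation}
\end{lemma}

\begin{proof}
  By density we may assume $g\in C_c^\infty$. Then $w$ is smooth by
  H\"ormander's theorem \cite{Hor}. Put
  \[
    G_0(z)^2=\sum_{j=0}^N\fint_{B(z,2\mu)}|(\mu^2T_0)^jw|^2 .
  \]
  Since $(\mu^2T_0)^jw=(1-R_\mu)^jR_\mu^{N-j}g$, Fubini's theorem and doubling
  give $\|G_0\|\lesssim\|g\|$. By \hyp{h:smooth} and doubling,
  \[
    \sup_{B(z,\mu)}|X_Iw|\lesssim\mu^{-|I|}G_0(z)\qquad\text{for }|I|\le3.
  \]
  This proves the $L^2$ bounds, because the divergences are bounded.

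  Suppose $d(z,z')<r<\mu$. A curve as in Definition~\ref{def:d} joins $z$ to
  $z'$ inside $B(z,\mu)$, and integration along it yields
  \[
    |Dw(z)-Dw(z')|\lesssim(r\mu^{-2}+r^2\mu^{-3})G_0(z)\le2r\mu^{-2}G_0(z).
  \]
  Let $r\downarrow d(z,z')$. If $d(z,z')\ge\mu$, use
  $|Dw|\lesssim\mu^{-1}G_0$ at both points. In either case
  \eqref{eq:hajlasz} holds with $G=C\mu^{-2}G_0$.
\end{proof}

Next we split a function into pieces of this kind.

\begin{lemma}\label{lem:decomposition}
  Let $u\in\dom\sqrt{T_0}$, $g_\mu=2N(u-R_\mu u)$ and $w_\mu=R_\mu^Ng_\mu$.
  Then
  \begin{equation}\label{eq:decomposition}
    u=R_1^Nu+\int_0^1w_\mu\frac{\mathrm{d}\mu}{\mu},\qquad
    \|u\|^2+\int_0^1\frac{\|g_\mu\|^2}{\mu^2}\frac{\mathrm{d}\mu}{\mu}
    \lesssim\|\sqrt{T_0}\,u\|^2 .
  \end{equation}
  The first integral converges in $V$ as an improper integral, and
  $\|u\|_V\lesssim\|\sqrt{T_0}\,u\|$.
\end{lemma}

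\begin{proof}
  We have $\mu\partial_\mu R_\mu^Nu=-w_\mu$ and $R_\mu^Nu\to u$ as $\mu\to0$,
  which gives the identity in $L^2$. The inequality in
  \eqref{eq:decomposition} follows from \eqref{eq:quadratic}. For $\mu\le\nu$
  we move all derivatives to the smoother factor and use
  \eqref{eq:bernstein}:
  \begin{equation}\label{eq:orthogonal}
    |\la w_\mu,w_\nu\ra_V|\le\|w_\mu\|\big(\|D^*Dw_\nu\|+\|Yw_\nu\|\big)
    \lesssim\frac\mu\nu\,\frac{\|g_\mu\|}{\mu}\,\frac{\|g_\nu\|}{\nu}.
  \end{equation}
  By Schur's test, for $0<\varepsilon<\varepsilon'\le1$,
  \[
    \Big\|\int_\varepsilon^{\varepsilon'}w_\mu\frac{\mathrm{d}\mu}{\mu}\Big\|_V^2
    \lesssim\int_\varepsilon^{\varepsilon'}\frac{\|g_\mu\|^2}{\mu^2}
    \frac{\mathrm{d}\mu}{\mu}.
  \]
  Since also $\|R_1^Nu\|_V\lesssim\|u\|$ by \eqref{eq:bernstein}, the claim
  follows.
\end{proof}

We now compare the rough problem with the smooth one. It is essential that the
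constant in \eqref{eq:comparison} does not depend on $r$.

\begin{lemma}\label{lem:comparison}
  Every $u\in W$ belongs to $\dom\sqrt{T_0}$, with
  $\|\sqrt{T_0}\,u\|\lesssim\|T_0u\|_{H^{-1}}$. If $r\in(0,1]$,
  $F\in L^2(M;\C^{m+1})$, and $h\in W$ solves $(r^{-2}+T)h=D^*F$, then
  \begin{equation}\label{eq:comparison}
    r^{-1}\|h\|+\|Dh\|+\|\sqrt{T_0}\,h\|\lesssim\|F\|.
  \end{equation}
\end{lemma}

\begin{proof}
  For $\varphi\in\dom T_0^*$, Lemma~\ref{lem:spaces} and
  Lemma~\ref{lem:decomposition} for the adjoint give
  \[
    |\la u,T_0^*\varphi\ra|=|\la T_0u,\varphi\ra|
    \le\|T_0u\|_{H^{-1}}\|D\varphi\|
    \lesssim\|T_0u\|_{H^{-1}}\|\sqrt{T_0^*}\,\varphi\|.
  \]
  So the first claim follows from \eqref{eq:duality}.

  Testing the equation for $h$ with $h$ gives
  $r^{-2}\|h\|^2+\alpha\|Dh\|^2\le\|F\|\|Dh\|$, which bounds the first two
  terms in \eqref{eq:comparison}. Moving the rough part into the source, we
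  find
  \[
    (r^{-2}+T_0)h=D^*\tilde F,\qquad\tilde F=F+(1-A)Dh,\qquad
    \|\tilde F\|\lesssim\|F\|.
  \]
  Let $h_0=T_0^{-1}D^*\tilde F\in W$. Then $h_0-R_rh_0\in W$ solves the same
  smooth equation as $h$, so the two are equal. As $R_r$ is a contraction that
  commutes with $\sqrt{T_0}$, the first claim yields
  $\|\sqrt{T_0}\,h\|\le2\|\sqrt{T_0}\,h_0\|\lesssim\|F\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
  Lemmas~\ref{lem:decomposition} and~\ref{lem:comparison} give continuous
  embeddings $W\subset\dom\sqrt{T_0}\subset V$. For $u\in W$ and
  $\varphi\in V$ we have
  \begin{equation}\label{eq:form}
    \ft(u,\varphi)=\la Tu,\varphi\ra,\qquad\ft(\varphi,u)=\la\varphi,T^*u\ra .
  \end{equation}
  Indeed, this is clear for $u\in C_c^\infty$, and both sides are continuous
  in $u\in W$.

  Let $\ft_0$ be the form with $A=1$, and let $u\in V$. For
  $\varphi\in\dom T_0^*$, by \eqref{eq:form} and
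  Lemma~\ref{lem:decomposition},
  \[
    |\la u,T_0^*\varphi\ra|=|\ft_0(u,\varphi)|
    \lesssim\|\ft_0(u,\cdot)\|_{V^*}\|\sqrt{T_0^*}\,\varphi\|.
  \]
  By \eqref{eq:duality} we conclude that $u\in\dom\sqrt{T_0}$ and
  \[
    \|u\|_V\lesssim\|\sqrt{T_0}\,u\|\lesssim\|\ft_0(u,\cdot)\|_{V^*}
    \lesssim\|u\|_V .
  \]

  For general $A$ we use
  $\ft_0(u,\varphi)=\ft(u,\varphi)+\la(1-A)Du,D\varphi\ra$. As $J$ is
  skew-adjoint, we obtain the two inequalities
  \[
    \|u\|_V\lesssim\|\ft(u,\cdot)\|_{V^*}+\|Du\|,\qquad
    \alpha\|Du\|^2\le\re\ft(u,u)\le\|\ft(u,\cdot)\|_{V^*}\|u\|_V .
  \]
  Young's inequality gives $\|u\|_V\lesssim\|\ft(u,\cdot)\|_{V^*}$. The same
  bound holds for the adjoint form, so the map is an isomorphism.
\end{proof}

\section{The square root estimate}\label{sec:kato}

For $\lambda\in(0,1]$ and $F\in L^2(M;\C^{m+1})$ put
\[
  E_\lambda=(1+\lambda^2T)^{-1},\qquad\Theta_\lambda F=\lambda E_\lambda D^*(AF).
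\]
Here $E_\lambda$ maps $H^{-1}$ to $W$ and is a contraction on $L^2$. For
$u\in W$ we have
\begin{equation}\label{eq:resolvent}
  \lambda^{-1}(u-E_\lambda u)=\lambda E_\lambda Tu
  =\lambda E_\lambda Yu+\Theta_\lambda Du .
\end{equation}
By \eqref{eq:quadratic}, we have to bound the left-hand side in
$L^2(\mathrm{d}z\,\mathrm{d}\lambda/\lambda)$. We first localise
$\Theta_\lambda$. We then replace the whole expression by a multiple of
$\Pi_\lambda Du$, and finally show that the multiplier defines a Carleson
measure.

\minisec{Localisation}

\begin{lemma}\label{lem:offdiagonal}
  There is $\kappa>0$ such that, for all $\lambda\in(0,1]$, cubes $Q$ and
  $F\in L^2$,
  \begin{equation}\label{eq:offdiagonal}
    \int_Q|\Theta_\lambda F|^2\lesssim
    \int_M\ee^{-2\kappa d(z,Q)/\lambda}|F(z)|^2\dd z .
  \end{equation}
\end{lemma}

\begin{proof}
  Let $f=d(\cdot,Q)$, $\kappa\le1$ and $\omega=\exp(-\kappa f_\lambda/\lambda)$,
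  with $f_\lambda$ from Lemma~\ref{lem:smoothing}. Then
  $\omega\approx\ee^{-\kappa f/\lambda}$ and
  \[
    \lambda^2|X_0\omega|+\lambda\sum_{i\ge1}|X_i\omega|\lesssim\kappa\omega .
  \]
  Multiplication by $\omega$ preserves $H^1$ and hence $H^{-1}$. It also
  preserves $W$, because $Y(\omega u)=\omega Yu+(X_0\omega)u$. For
  $u=\Theta_\lambda F\in W$, the identity $\re\la Y(\omega u),\omega u\ra=0$
  gives
  \[
    \lambda^2|\re\la Yu,\omega^2u\ra|\lesssim\kappa\|\omega u\|^2 .
  \]
  Furthermore $\lambda|D(\omega^2u)-\omega^2Du|\lesssim\kappa\omega^2|u|$.
  Testing $u+\lambda^2Tu=\lambda D^*(AF)$ with $\omega^2u$, we find
  \[
    \|\omega u\|^2+\alpha\lambda^2\|\omega Du\|^2
    \le C\big(\kappa\|\omega u\|+\|\omega F\|\big)
    \big(\|\omega u\|+\lambda\|\omega Du\|\big).
  \]
  For small $\kappa$ this implies $\|\omega u\|\lesssim\|\omega F\|$.
\end{proof}

For $F\in L^2+L^\infty$, the lemma shows that
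$\Theta_\lambda(\ind_{B(z_0,R)}F)$ converges in $L^2_{\mathrm{loc}}$ as
$R\to\infty$. We call the limit $\Theta_\lambda F$; it still satisfies
\eqref{eq:offdiagonal}. In particular we can define
$\gamma_\lambda(z)\in\C^{m+1}$, jointly measurable in $(\lambda,z)$, by
\[
  \gamma_\lambda\cdot\xi=\Theta_\lambda\xi
  \qquad\text{for constant }\xi\in\C^{m+1},
\]
where the dot is the bilinear product. By \eqref{eq:sums},
\begin{equation}\label{eq:gamma}
  \fint_Q|\gamma_\lambda|^2\lesssim1\quad\text{for $Q$ of scale $\lambda$},
  \qquad\text{and so}\qquad
  \|\gamma_\lambda\cdot\Pi_\lambda F\|\lesssim\|\Pi_\lambda F\|.
\end{equation}

\minisec{The principal part}

Define the error term
\begin{equation}\label{eq:Psi}
  \Psi_\lambda u=\lambda^{-1}(u-E_\lambda u)-\gamma_\lambda\cdot\Pi_\lambda Du .
\end{equation}
For fixed $\lambda$, this is a bounded operator from $H^1$ to $L^2$.

\begin{lemma}\label{lem:principal}
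  For $u\in V$ we have
  $\displaystyle\int_0^1\|\Psi_\lambda u\|^2\frac{\mathrm{d}\lambda}{\lambda}
  \lesssim\|\sqrt{T_0}\,u\|^2$.
\end{lemma}

\begin{proof}
  Let $\theta=\vartheta/4$. We claim that, for $\lambda,\mu\in(0,1]$ and
  $g\in L^2$,
  \begin{equation}\label{eq:schur}
    \|\Psi_\lambda R_\mu^Ng\|\lesssim
    \min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^{\theta}\,\frac{\|g\|}{\mu}.
  \end{equation}
  Granting this, we insert the decomposition \eqref{eq:decomposition} and
  obtain
  \[
    \|\Psi_\lambda u\|\lesssim\lambda^\theta\|u\|+\int_0^1
    \min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^{\theta}
    \frac{\|g_\mu\|}{\mu}\frac{\mathrm{d}\mu}{\mu}.
  \]
  The lemma then follows from Schur's test. By density it suffices to prove
  \eqref{eq:schur} for $g\in C_c^\infty$. Write $w=R_\mu^Ng$.

  \emph{Case $\mu\le\lambda$.} We use \eqref{eq:gamma} and sum the square of
  Lemma~\ref{lem:average} over the cubes of scale $\lambda$. This gives
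  \[
    \|\Psi_\lambda w\|\lesssim\lambda^{-1}\|w\|+\|\Pi_\lambda Dw\|
    \lesssim(\tau\lambda)^{-1}\|w\|+\tau^{\vartheta/2}\|Dw\|.
  \]
  Now take $\tau=(\mu/\lambda)^{1/2}$ and apply \eqref{eq:bernstein}.

  \emph{Case $\lambda\le\mu$.} With $F=Dw$, formula \eqref{eq:resolvent} gives
  \[
    \Psi_\lambda w=\lambda E_\lambda Yw
    +(\Theta_\lambda F-\gamma_\lambda\cdot\Pi_\lambda F).
  \]
  By \eqref{eq:bernstein}, the first term has norm
  $\lesssim\lambda\mu^{-2}\|g\|$. On a cube $Q$ of scale $\lambda$, the second
  term equals $\Theta_\lambda(F-F_Q)$. By \eqref{eq:hajlasz},
  \[
    |F(z)-F_Q|\lesssim\big(\lambda+d(z,Q)\big)\big(G(z)+G_Q\big)
    \qquad\text{for all }z\in M.
  \]
  Hence \eqref{eq:offdiagonal} and \eqref{eq:sums} yield
  \[
    \sum_Q\int_Q|\Theta_\lambda(F-F_Q)|^2
    \lesssim\lambda^2\sum_Q\int_M\ee^{-\kappa d(z,Q)/\lambda}
    \Big(G(z)^2+\fint_QG^2\Big)\dd z
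    \lesssim\lambda^2\|G\|^2 .
  \]
  Since $\|G\|\lesssim\mu^{-2}\|g\|$, this proves \eqref{eq:schur}.
\end{proof}

\minisec{The Carleson estimate}

\begin{lemma}\label{lem:carleson}
  For every cube $Q$ we have
  $\displaystyle\int_0^{\ell(Q)}\!\!\int_Q|\gamma_\lambda|^2
  \frac{\mathrm{d}z\dd\lambda}{\lambda}\lesssim|Q|$.
\end{lemma}

\begin{proof}
  \emph{Step 1: test functions.} Fix a cube $Q$ of size $\ell$ and a unit
  vector $\xi\in\C^{m+1}$. We construct $b\in L^2(M;\C^{m+1})$ such that
  \begin{equation}\label{eq:test}
    \|b\|^2\le C_0^2|Q|,\qquad\re(\bar\xi\cdot b_Q)\ge\frac12,\qquad
    \int_0^\ell\!\!\int_Q|\gamma_\lambda\cdot\Pi_\lambda b|^2
    \frac{\mathrm{d}z\dd\lambda}{\lambda}\lesssim|Q|,
  \end{equation}
  with $C_0\ge1$ independent of $Q$ and $\xi$.

  Let $U=\{z:d(z,Q)<\ell\}$ and $r=\varepsilon\ell$, where
  $\varepsilon\in(0,1)$ is chosen below. Let $h\in W$ solve
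  \[
    (r^{-2}+T)h=-D^*(A\xi\ind_U),\qquad\text{and put}\qquad b=\xi\ind_U+Dh .
  \]
  Since $|U|\lesssim|Q|$, the comparison estimate \eqref{eq:comparison} gives
  \begin{equation}\label{eq:h}
    r^{-1}\|h\|+\|Dh\|+\|\sqrt{T_0}\,h\|\lesssim|Q|^{1/2},
  \end{equation}
  uniformly in $\varepsilon$. This proves the first property in
  \eqref{eq:test}. Lemma~\ref{lem:average} with $\tau=\varepsilon^{1/2}$ shows
  that
  \[
    |b_Q-\xi|=|(Dh)_Q|\lesssim\varepsilon^{1/2}+\varepsilon^{\vartheta/4}.
  \]
  We fix $\varepsilon$, independently of $Q$ and $\xi$, so that
  $|b_Q-\xi|\le1/2$. This gives the second property.

  By \eqref{eq:resolvent} and the equation for $h$,
  \[
    \lambda^{-1}(h-E_\lambda h)=-\lambda r^{-2}E_\lambda h
    -\Theta_\lambda(\xi\ind_U).
  \]
  For $\lambda\le\ell$ we have $\Pi_\lambda(\xi\ind_U)=\xi$ on $Q$. Therefore
  \eqref{eq:Psi} shows that, on $Q$,
  \[
    \gamma_\lambda\cdot\Pi_\lambda b
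    =\Theta_\lambda(\xi\ind_{M\setminus U})-\lambda r^{-2}E_\lambda h
    -\Psi_\lambda h .
  \]
  By \eqref{eq:offdiagonal} and \eqref{eq:sums}, the square of the first term
  has integral $\lesssim\ee^{-\kappa\ell/\lambda}|Q|$ over $Q$. By
  \eqref{eq:h}, the square of the second has integral
  $\lesssim(\lambda/r)^2|Q|$. Both bounds are integrable against
  $\mathrm{d}\lambda/\lambda$ on $(0,\ell)$, with a total of
  $\lesssim\varepsilon^{-2}|Q|$. The third term contributes
  $\lesssim\|\sqrt{T_0}\,h\|^2\lesssim|Q|$, by Lemma~\ref{lem:principal} and
  \eqref{eq:h}. This proves \eqref{eq:test}.

  \emph{Step 2: stopping time.} Let $\sigma=1/(256C_0^3)$. Consider the
  maximal subcubes $Q'$ of $Q$ for which
  \[
    \re(\bar\xi\cdot b_{Q'})<\frac14\qquad\text{or}\qquad
    \fint_{Q'}|b|>\frac1{8\sigma}.
  \]
  Let $U_1$ be the union of those that satisfy the first condition, and $U_2$
  the union of the others. By \eqref{eq:test},
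  \[
    \frac{|Q|}2\le\re\int_Q\bar\xi\cdot b
    \le\frac{|Q|}4+C_0|Q|^{1/2}|Q\setminus U_1|^{1/2},
    \qquad|U_2|\le8\sigma\int_Q|b|\le\frac{|Q|}{32C_0^2}.
  \]
  Thus $|Q\setminus U_1|\ge|Q|/(16C_0^2)$, and
  \begin{equation}\label{eq:packing}
    \sum_{Q'}|Q'|\le(1-c_0)|Q|,\qquad c_0=\frac1{32C_0^2}.
  \end{equation}

  \emph{Step 3: iteration.} Finitely many cones
  \[
    \Gamma_\xi=\big\{\gamma\in\C^{m+1}:
    \big|\gamma-|\gamma|\bar\xi\big|\le\sigma|\gamma|\big\},\qquad|\xi|=1,
  \]
  cover $\C^{m+1}$. Fix one of them and $\lambda_0\in(0,1)$, and put
  \[
    \nu(Q)=\int_0^{\ell(Q)}\!\!\int_Q\ind_{\lambda>\lambda_0}\,
    \ind_{\gamma_\lambda(z)\in\Gamma_\xi}\,|\gamma_\lambda(z)|^2
    \frac{\mathrm{d}z\dd\lambda}{\lambda},\qquad
    K=\sup_Q\frac{\nu(Q)}{|Q|}.
  \]
  By \eqref{eq:gamma}, $K$ is finite. Suppose that
  $(z,\lambda)\in Q\times(0,\ell(Q)]$ lies in none of the boxes
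  $Q'\times(0,\ell(Q')]$ from Step~2. Then the cube of scale $\lambda$
  containing $z$ satisfies neither stopping condition. So
  $\beta=\Pi_\lambda b(z)$ has $\re(\bar\xi\cdot\beta)\ge1/4$ and
  $\sigma|\beta|\le1/8$, and consequently
  \[
    |\gamma\cdot\beta|\ge|\gamma|\big(|\bar\xi\cdot\beta|-\sigma|\beta|\big)
    \ge|\gamma|/8\qquad\text{for }\gamma\in\Gamma_\xi .
  \]
  With \eqref{eq:test} and \eqref{eq:packing} we obtain
  \[
    \nu(Q)\le C|Q|+\sum_{Q'}\nu(Q')\le\big(C+(1-c_0)K\big)|Q|.
  \]
  Hence $K\le C/c_0$. Let $\lambda_0\to0$ and sum over the cones.
\end{proof}

\minisec{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:kato}]
  Let $u\in V$. Lemma~\ref{lem:carleson} and the dyadic Carleson embedding
  theorem, a consequence of Doob's maximal inequality, give
  \[
    \int_0^1\|\gamma_\lambda\cdot\Pi_\lambda Du\|^2
    \frac{\mathrm{d}\lambda}{\lambda}\lesssim\|Du\|^2 .
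  \]
  Together with \eqref{eq:Psi}, Lemma~\ref{lem:principal} and
  Theorem~\ref{thm:energy}, this bounds the right-hand side of
  \eqref{eq:quadratic} for $S=T$ by $C\|u\|_V^2$. The same applies to $T^*$.
  Thus $u$ lies in the domains of both square roots, and
  \begin{equation}\label{eq:upper}
    \|\sqrt T\,u\|+\|\sqrt{T^*}\,u\|\lesssim\|u\|_V .
  \end{equation}

  Conversely, let $u\in\dom T\subset W\subset V$. For $\varphi\in V$, by
  \eqref{eq:form} and \eqref{eq:upper},
  \[
    |\ft(u,\varphi)|=|\la Tu,\varphi\ra|
    =|\la\sqrt T\,u,\sqrt{T^*}\varphi\ra|\lesssim\|\sqrt T\,u\|\,\|\varphi\|_V .
  \]
  Theorem~\ref{thm:energy} gives $\|u\|_V\lesssim\|\sqrt T\,u\|$. As $\dom T$
  is a core for $\sqrt T$, this extends to $\dom\sqrt T$ and shows
  $\dom\sqrt T\subset V$. The same holds for $T^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lipschitz}]
  By Theorem~\ref{thm:kato} we may assume
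  $0<\eta=\|A'-A\|_{L^\infty}\le\alpha/4$. For complex $|\zeta|<\alpha/2$, the
  coefficients $A+\zeta(A'-A)/\eta$ are uniformly elliptic. Let $T_\zeta$ be
  the associated operators. Their resolvents depend holomorphically on
  $\zeta$, and hence so does
  $T_\zeta^{-1/2}=\frac2\pi\int_0^\infty(s^2+T_\zeta)^{-1}\dd s$. For
  $f,g\in L^2$, Theorem~\ref{thm:kato} gives
  $|\la T_\zeta^{-1/2}f,g\ra|\lesssim\|f\|\|g\|_{V^*}$. Cauchy's estimate and
  the density of $L^2$ in $V^*$ yield
  \[
    \|(T')^{-1/2}-T^{-1/2}\|_{L^2\to V}\lesssim\eta .
  \]
  Finally, $\sqrt T-\sqrt{T'}=\sqrt T\big((T')^{-1/2}-T^{-1/2}\big)\sqrt{T'}$
  on $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kinetic}]
  Here $Y=X_0$. For $s>0$, the operator $s+L$ has the form \eqref{eq:T} with
  $A=\operatorname{diag}(s,a)$, so $L$ is maximal accretive. Let $\delta_\rho$
  be the dilations, with $\delta_\rho(x,v)=(\rho^3x,\rho v)$ in case (b). We
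  apply Theorem~\ref{thm:kato} with $A=\operatorname{diag}(1,a\circ\delta_\rho)$
  to $u\circ\delta_\rho$ and scale back. This gives, uniformly in $\rho>0$,
  \[
    \|(\rho^{-2}+L)^{1/2}u\|\approx\rho^{-1}\|u\|+\sum_{i=1}^m\|X_iu\|
    +\||X_0|^{1/2}u\|.
  \]
  The operators $(\rho^{-2}+L)^{1/2}$ have the same domain as $\sqrt L$ and
  converge to it on this domain as $\rho\to\infty$ \cite[Section~3.1]{Haase}.
  This proves the first claim.

  In the two kinetic cases $\partial_{x_i}=[X_i,X_0]$. So
  Lemma~\ref{lem:mollifier} gives, for $w=R_\mu^Ng$,
  \[
    \||\nabla_x|^{2/3}w\|\le\|w\|^{1/3}\|\nabla_xw\|^{2/3}\lesssim\mu^{-2}\|g\|.
  \]
  Thus \eqref{eq:orthogonal} also holds for the scalar product
  $\la|\nabla_x|^{1/3}\cdot,|\nabla_x|^{1/3}\cdot\ra$. The proof of
  Lemma~\ref{lem:decomposition} now yields
  $\||\nabla_x|^{1/3}u\|\lesssim\|u\|_V$, and scaling removes the term
  $\|u\|$. Lastly, \eqref{eq:propagation} holds because $\ee^{-tL}$ is a
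  contraction that commutes with $\sqrt L$.
\end{proof}

\appendix

\section{The function spaces}\label{sec:spaces}

The energy identity for weak solutions is also obtained from the smooth
problem.

\begin{proof}[Proof of Lemma~\ref{lem:spaces}]
  Apply Lemma~\ref{lem:smoothing} to $f=d(\cdot,z_0)$ with $r=1$, and compose
  $f_1/R$ with a fixed cutoff. This gives $\chi_R\in C_c^\infty(M;[0,1])$ with
  $\chi_R\to1$ pointwise and $|X_i\chi_R|\lesssim1/R$ for $0\le i\le m$. With
  Friedrichs' lemma on mollification, it follows that $C_c^\infty$ is dense in
  $H^1$ and, for the graph norm, in $\{u\in L^2:Yu\in L^2\}$. Hence $Y$ is
  skew-adjoint, $H^{-1}$ is a space of distributions, and $W$ is a Hilbert
  space.

  Suppose $u\in H^1$ and $T_0u=0$. Then $u$ is smooth by \cite{Hor}, and
  testing with $\chi_R^2u$ gives
  \[
    \|\chi_Ru\|^2\le\int_M\Big(\chi_R|X_0\chi_R|+\sum_{i\ge1}|X_i\chi_R|^2\Big)|u|^2
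    \longrightarrow0 .
  \]
  So $T_0$ is injective on $H^1$, and likewise $T_0^*$. By the Hahn--Banach
  theorem, $T_0(C_c^\infty)$ is dense in $H^{-1}$.

  For $u\in C_c^\infty$ we have $\alpha\|Du\|^2\le\re\la Tu,u\ra$ and
  $Yu=Tu-D^*ADu$, so that
  \begin{equation}\label{eq:apriori}
    \|Du\|+\|Yu\|_{H^{-1}}\lesssim\|Tu\|_{H^{-1}}.
  \end{equation}
  Given $g\in H^{-1}$, choose $u_k\in C_c^\infty$ with $T_0u_k\to g$. By
  \eqref{eq:apriori} for $T_0$, the sequence converges in $W$ to a solution of
  $T_0u=g$. Thus $T_0:W\to H^{-1}$ is an isomorphism. By injectivity, every
  element of $W$ is such a limit, so $C_c^\infty$ is dense in $W$.

  The antisymmetry of $Y$ and \eqref{eq:apriori} therefore extend to $W$. The
  method of continuity along the coefficients $(1-s)+sA$, $s\in[0,1]$, shows
  that $T:W\to H^{-1}$ is an isomorphism. The same holds for $s+T$ with
  $s\ge0$, which is again of the form \eqref{eq:T}. Together with
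  $\re\la Tu,u\ra\ge\alpha\|u\|^2$, this shows that $T-\alpha$ is maximal
  accretive in $L^2$. By antisymmetry, $T^*$ extends $-Y+D^*A^*D$. The latter
  is maximal accretive as well, so the two coincide.
\end{proof}

\section{Verification of the hypotheses}\label{sec:verification}

We say that there are \emph{uniform charts} if there is $c\in(0,1)$ such that,
for all $z\in M$ and $r\in(0,1]$, some diffeomorphism $\Phi$ from the
Euclidean unit ball $\mathbb B_1$ onto an open subset of $M$ has the following
properties, with bounds independent of $z$ and $r$.
\begin{enumerate}
\item[(i)] $\Phi(0)=z$, $B(z,cr)\subset\Phi(\mathbb B_{1/2})$ and
  $\Phi(\mathbb B_1)\subset B(z,r/c)$.
\item[(ii)] The fields $Z_0=\Phi^*(r^2X_0)$ and $Z_i=\Phi^*(rX_i)$ are bounded
  in every $C^k$. At each point, some of their iterated brackets of bounded
  length form a basis whose determinant is bounded away from zero.
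\item[(iii)] The density $\Phi^*(\mathrm{d}z)$ is a constant times a function
  that is bounded below and bounded in every $C^k$.
\end{enumerate}

\begin{lemma}\label{lem:charts}
  Uniform charts and \hyp{h:doubling} imply \hyp{h:cutoff} and
  \hyp{h:smooth}.
\end{lemma}

\begin{proof}
  For a given radius we use the chart at $c$ times this radius, whose image
  lies in the given ball. Pushing forward a fixed cutoff between
  $\mathbb B_{1/2}$ and $\mathbb B_1$ gives \hyp{h:cutoff}.

  In the chart, $r^2T_0$ and $r^2T_0^*$ become operators
  \[
    P=\pm Z_0-\sum_{i\ge1}Z_i^2+\sum_{i\ge1}b_iZ_i+e
  \]
  with real coefficients $b_i,e$ that are bounded in every $C^k$. We use the
  subelliptic estimate of H\"ormander and Kohn \cite{Hor,Kohn}; see also
  \cite[Chapter~5]{BB}. It states that there is $\epsilon>0$ such that, for
  $s\ge0$ and cutoffs $\zeta_1,\zeta_2\in C_c^\infty(\mathbb B_1)$ with
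  $\zeta_2=1$ near the support of $\zeta_1$,
  \[
    \|\zeta_1w\|_{H^{s+\epsilon}}\le C\big(\|\zeta_2Pw\|_{H^s}
    +\|\zeta_2w\|_{L^2}\big)
  \]
  in the Euclidean Sobolev spaces. Here $\epsilon$ and $C$ depend on $P$ only
  through the bounds in (ii) and those on $b_i,e$. Iterate this $N$ times,
  where $N\epsilon>3+\frac12\dim M$. Sobolev's embedding gives
  \[
    \|w\|_{C^3(\mathbb B_{1/2})}\le C\sum_{j=0}^N\|P^jw\|_{L^2(\mathbb B_1)}.
  \]
  By (i) and doubling, $|\Phi(\mathbb B_1)|\approx|B(z,r/c)|$. With (iii),
  this is \hyp{h:smooth}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
  We check \hyp{h:doubling} and the existence of uniform charts.

  (a) The fields are divergence free, and $d$ is left invariant and
  homogeneous. Hence closed balls are compact and $|B(z,r)|$ is a constant
  times a power of $r$. In exponential coordinates take
  $\Phi(y)=z\circ\delta_r(y)$. Then $Z_i=X_i$ for all $i$, and the density is
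  constant.

  (b) Curves lift to the kinetic group on $\R^{1+2n}$, so the balls of
  $\R^{2n}$ are the projections of the balls of that group. By homogeneity,
  $B((x_0,v_0),r)$ is therefore comparable, up to a fixed change of $r$, with
  \[
    \{(x_0+tv_0+y,\,v_0+q):|t|<r^2,\ |y|<r^3,\ |q|<r\}.
  \]
  Its volume is comparable with $r^{4n-1}(r+|v_0|)$, which gives
  \hyp{h:doubling}. Rotate so that $v_0=|v_0|e_1$; this only changes
  $X_1,\dots,X_n$ by an orthogonal matrix. Write $y=(y_1,y')$ and
  $q=(q_1,q')$, and take
  \[
    \Phi(y,q)=\big(x_0+(r^2(r+|v_0|)y_1,\,r^3y'),\ v_0+rq\big).
  \]
  Then (i) and (iii) hold. We have $Z_i=\partial_{q_i}$ and
  \[
    Z_0=\big(s+(1-s)q_1\big)\partial_{y_1}+q'\cdot\nabla_{y'},\qquad
    s=\frac{|v_0|}{r+|v_0|}\in[0,1].
  \]
  The brackets $[Z_i,Z_0]$ give $(1-s)\partial_{y_1}$ and $\nabla_{y'}$, and
  subtracting multiples of these from $Z_0$ gives $s\partial_{y_1}$. So (ii)
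  holds.

  (c) On a compact manifold, the doubling property for small radii and the
  existence of uniform charts are the scaling theorem of Nagel, Stein and
  Wainger \cite{NSW}. We use it in the form for H\"ormander vector fields with
  formal degrees \cite[Theorem~3.3.7]{Street}, with the degrees $2,1,\dots,1$.
  Doubling for large radii follows from compactness.
\end{proof}

\end{document}
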